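\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Hol}{\oplus\mathrm{Holant}}
\newcommand{\CSP}{\oplus\mathrm{CSP}}
\newcommand{\PP}{\oplus\mathrm{P}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\St}{\mathrm{St}}

\title{3-minors and the complexity of parity Holant problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A finite collection of set systems defines a parity Holant problem, in which one counts, modulo two, the consistent choices of feasible sets in a network. Guo, Lu and Valiant classified these problems for symmetric set systems. We classify them for all set systems: each is either solvable in polynomial time or $\PP$-complete. We also determine the vanishing collections, those for which the count is always even, and so obtain a decidable criterion. The proof uses the fact that Penrose contraction is always available in a reduction, together with the excluded $3$-minors for binary delta-matroids.
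\end{abstract}

\maketitle

\section{Introduction}

A \emph{set system} $f$ consists of a finite ground set $E=E(f)$ and a family of subsets of $E$, its \emph{feasible sets}. It is \emph{proper} if it has a feasible set, and \emph{symmetric} if feasibility depends only on size. We write $f(X)=1$ when $X$ is feasible and $f(X)=0$ otherwise. In complexity theory this function is called a signature.

A \emph{network} over a collection $\cC$ of set systems consists of finitely many disjoint copies of members of $\cC$, the \emph{vertices}, and some disjoint pairs of their elements, the \emph{edges}. The two elements of an edge are \emph{joined}, and the elements in no edge are \emph{free}. A \emph{solution} chooses a feasible set at each vertex so that, in each edge, both elements or neither are chosen. The \emph{value} of the network is the set system on the free elements in which $X$ is feasible when an odd number of solutions have $X$ as their set of chosen free elements. A network with no free elements is \emph{closed}, and its value is the parity of its number of solutions. The problem $\Hol(\cC)$ asks for the value of a given closed network over $\cC$.

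For example, if the feasible sets at each vertex are the singletons, then the solutions are the perfect matchings of a graph. Counting them is $\#\mathrm{P}$-complete, yet their parity is given by a determinant. Thus hardness results for exact counting, including the recent dichotomy for complex-valued Boolean Holant problems~\cite{LMW}, do not settle the parity problem.

Faben~\cite{Faben} classified the parity problems in which a variable may be shared by any number of constraints. Guo, Lu and Valiant~\cite{GLV} proved that, for symmetric set systems, $\Hol(\cC)$ is either solvable in polynomial time or $\PP$-complete. Their tractable collections are of four kinds: affine, matchgate, Fibonacci and vanishing. Here $\cC$ is \emph{vanishing} if every non-empty closed network over it has value $0$. Their work leaves two questions: what happens without symmetry, and which collections are vanishing? As far as we know, both have remained open. Over the complex numbers, vanishing was studied by Cai, Guo and Williams~\cite{CGW} and, using invariant theory, by Cai and Young~\cite{CY}.

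Our approach comes from delta-matroid theory. Bonin, Chun and Noble~\cite{BCN} showed that, if Penrose contraction is allowed alongside deletion and contraction, then the infinitely many excluded minors for vf-safe delta-matroids give way to a single three-element set system, up to twisted duality. For binary delta-matroids there are two. The three minor operations are exactly the three ways of joining an element to a proper one-element set system, and Penrose contraction can be simulated in every parity Holant problem. When the other two operations can also be simulated, the two excluded $3$-minors lead to the affine and the Fibonacci cases. Reducing to three elements is also the strategy of Backens~\cite{Backens} over the complex numbers.

Our main result, Theorem~\ref{thm:main}, is a dichotomy for every finite collection of set systems. The four kinds of tractable collection in~\cite{GLV} extend to this setting, with binary delta-matroids in the role of matchgates. There is one further kind, described by the middle layers of the loop complements. Part of its description is due to Meng, Wang and Xia~\cite{MWX}, and part of its algorithm to Guan, Shao and Shi~\cite{GSS}, who studied Eulerian orientations. In the final section we prove Theorem~\ref{thm:vanishing}, which lists the vanishing collections.

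\section{Background}

Throughout, $\cC$ is a finite collection of proper set systems with non-empty ground sets. (A network with an improper vertex has no solutions.) Reductions are polynomial-time Turing reductions. Every problem $\Hol(\cC)$ lies in $\PP$, and we call $\cC$ \emph{hard} if this problem is $\PP$-complete.

The non-zero vectors of $\F_2^2$ are $e_0=(1,0)$, $e_1=(0,1)$ and $j=(1,1)$. We regard a set system on $E$ as a tensor in $(\F_2^2)^{\otimes E}$. Direct sums of set systems are then tensor products, two-element set systems are $2\times2$ matrices, and joining two elements is contraction with $\langle x,y\rangle=x_0y_0+x_1y_1$. Cutting an edge of a closed network gives a matrix whose trace is the value of the network.

Twisting at an element applies $\sigma=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ to its tensor factor, and loop complementation applies $\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$; see~\cite{BH}. These matrices generate $\mathrm{GL}_2(\F_2)$, so the \emph{twisted duals} of $f$ are obtained by applying an invertible matrix to each factor. The \emph{dual} of $f$ is its twist at all elements.

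Joining an element of $f$ to $e_0$ or $e_1$ \emph{fixes} it to $0$ or $1$. If the results are $f_0$ and $f_1$, then joining it to $j$ gives $f_0+f_1$. When they are proper, these three set systems are the deletion, the contraction and the Penrose contraction of the element. The \emph{$3$-minors} of a proper set system are the proper set systems obtained by repeating these operations.

For a symmetric matrix $A$ over $\F_2$, the feasible sets of $D(A)$ are the index sets of the non-singular principal submatrices, including $\emptyset$. The twists of these set systems are the \emph{binary delta-matroids}. They include the binary matroids, regarded as systems of bases~\cite{Bouchet}. We write $U_{r,n}$ for the uniform matroid, so $U_{1,2}=\sigma$. Let
\[S_n=([n],\{\emptyset,[n]\}),\qquad F_{n,r}=([n],\{X:|X|\not\equiv r \bmod 3\}),\qquad B_1=F_{3,1}.\]
The following result is \cite[Corollary~5.11]{BCN}.

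\begin{theorem}\label{thm:BCN}
Every proper set system that is not a binary delta-matroid has a $3$-minor isomorphic to a twisted dual of $S_3$ or of $B_1$.
\end{theorem}

A set system is \emph{affine} if $X\triangle Y\triangle Z$ is feasible whenever $X$, $Y$ and $Z$ are. An instance of $\CSP(\cD)$ is a list of constraints, each applying a member of $\cD$ to a tuple of Boolean variables, and the task is to find the parity of the number of satisfying assignments. We need the following part of Faben's work~\cite{Faben}.

\begin{theorem}\label{thm:Faben}
If a finite collection $\cD$ contains $e_0$ and a set system that is not affine, then $\CSP(\cD)$ is $\PP$-complete. Counting the independent sets, or equivalently the vertex covers, of a graph modulo two is also $\PP$-complete.
\end{theorem}

The next lemma supplies our reductions. The device of duplicating an instance is taken from~\cite{GLV}.

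\begin{lemma}\label{lem:avail}
The problem $\Hol(\cC\cup\{f\})$ reduces to $\Hol(\cC)$ if
\begin{enumerate}
\item[(i)] $f$ is the value of a network over $\cC$, or
\item[(ii)] $f^{\otimes m}\in\cC$ for some $m\geq1$, or
\item[(iii)] $f=j$.
\end{enumerate}
Moreover, $\cC$ is vanishing if and only if $\cC\cup\{j\}$ is.
\end{lemma}

\begin{proof}
For (i), substitute the network for each copy of $f$. For (ii), take $m$ copies of the instance and regard the $m$ copies of each occurrence of $f$ as one vertex. The value is raised to the power $m$, so it is unchanged.

For (iii), an instance in which two copies of $j$ are joined has value $0$. Otherwise, remove the copies of $j$, and let $g$ be the value of what remains. The instance has value $\sum_Xg(X)=\sum_Xg(X)^2$. This is the value of two copies of the remaining network with corresponding free elements joined. The new network is non-empty if the instance is, which gives the last assertion.
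\end{proof}

We call a set system \emph{available} if it is obtained from $\cC$ by finitely many applications of (i)--(iii). Adding finitely many available set systems to $\cC$ does not change the complexity of the problem.

Let $\hat f$ be the loop complement of $f$ on its whole ground set. Write $u^Yv^{E-Y}$ for the tensor with $u$ in the factors indexed by $Y$ and $v$ elsewhere. Then
\begin{equation}\label{eq:hat}
\hat f(Y)=\sum_{X\subseteq Y}f(X)=\langle f,j^Ye_0^{E-Y}\rangle
\quad\text{and}\quad
f=\sum_Y\hat f(Y)\,e_1^Yj^{E-Y}.
\end{equation}
We say that $f$ is \emph{light} if every feasible set of $\hat f$ has size at most $|E|/2$. Its \emph{core} is then the set system on $E$, possibly improper, formed by those of size exactly $|E|/2$. A collection is light if all its members are. Substituting $e_1+cj$ for $e_1$ in \eqref{eq:hat} does not affect the terms with $|Y|$ greatest. In particular, the dual of a light set system is light and has the same core.

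An \emph{oriented network} is defined in the same way as a network, except that a solution must choose exactly one element of each edge. Thus its edges are contractions with $\varepsilon(x,y)=x_0y_1+x_1y_0$.

\begin{lemma}\label{lem:core}
The value of a network with light vertices is light. Its core is the value of the oriented network obtained by replacing each vertex by its core. In particular, if the networks are closed, then their values are equal.
\end{lemma}

\begin{proof}
Expand each vertex by \eqref{eq:hat}. We have $\langle j,j\rangle=0$ and $\langle e_1,j\rangle=\langle e_1,e_1\rangle=1$, so a choice of feasible sets of the loop complements contributes exactly when it meets every edge. At most half of all the elements are chosen, so at most half of the free elements are. Equality holds exactly when each edge is met once and each chosen set is feasible in the core.
\end{proof}

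\section{Polynomial-time cases}

A set system is \emph{Fibonacci} if it is a direct sum of twists of set systems $F_{n,r}$ with $n\geq1$. These are best understood over $\F_4=\{0,1,\omega,\omega^2\}$. The vectors $\alpha=(\omega,\omega^2)$ and $\beta=(\omega^2,\omega)$ are orthonormal. The \emph{transform} $\tilde f\colon\{0,1\}^E\to\F_4$ lists the coordinates of $f$ in this basis, and the transform of the value of a network is computed by contracting the transforms of its vertices.

Squaring coordinates exchanges $\alpha$ and $\beta$. Hence the transforms of set systems are the functions $\varphi$ with $\varphi(\bar x)=\varphi(x)^2$, where $\bar x$ is the complement of $x$. We call such functions \emph{real}. A \emph{block} is a function whose support consists of two complementary strings.

\begin{lemma}\label{lem:fib}
A set system is Fibonacci if and only if its transform is a tensor product of blocks. The transform of every twisted dual of $B_1$ is a block.
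\end{lemma}

\begin{proof}
For $c\neq0$, the tensor $c\alpha^{\otimes n}+c^2\beta^{\otimes n}$ takes the value $y+y^2$ at $X$, where $y=c\omega^{n+|X|}$. This is zero exactly when $y=1$, so these tensors are the set systems $F_{n,r}$. As $\sigma$ exchanges $\alpha$ and $\beta$, the real blocks are the transforms of their twists.

A block with values $a$ and $b$ becomes real when multiplied by $b/a^2$. So a real tensor product of blocks is a constant $c$ times a product of real blocks, and $c=c^2$ forces $c=1$. Finally, $\mathrm{GL}_2(\F_2)$ is generated by $\sigma$ and $\left(\begin{smallmatrix}0&1\\1&1\end{smallmatrix}\right)$, and the latter has eigenvectors $\alpha$ and $\beta$. Twisted duality therefore takes blocks to blocks.
\end{proof}

The algorithms in the next result are standard; compare~\cite{GLV}.

\begin{proposition}\label{prop:easy}
If the members of $\cC$ are all affine, all Fibonacci, or all binary delta-matroids, then $\Hol(\cC)$ is solvable in polynomial time.
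\end{proposition}

\begin{proof}
In the affine case, use Gaussian elimination. In the Fibonacci case, split the transform of each vertex into blocks. In each component of the resulting network, at most two assignments contribute.

For binary delta-matroids, a twist can be effected by attaching a copy of
$\sigma=\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$.
Both factors, viewed as set systems, have the form $D(A)$. So we may assume that the direct sum of all the vertices is $D(A)$. Let $\pi$ exchange the two elements of each edge, and let $P$ be its permutation matrix. Expanding the determinant gives
\[\det(A+P)=\sum_X\det A[X,\pi X].\]
Since $A$ is symmetric, the terms for $X$ and $\pi X$ cancel unless $X=\pi X$. The remaining terms sum to the value of the network.
\end{proof}

A set system is \emph{equicardinal} if its feasible sets have a common size, say $r$. It is then \emph{upper affine} if, for all feasible $X$, $Y$ and $Z$, the set $X\triangle Y\triangle Z$ is feasible or has size greater than $r$. It is \emph{lower affine} if this set is always feasible or of size less than $r$. These conditions come from~\cite{MWX}. The linear programming argument below is due to Guan, Shao and Shi~\cite{GSS}, and is included for completeness.

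\begin{proposition}\label{prop:lighteasy}
If $\cC$ is light and its proper cores are all binary matroids, all upper affine, or all lower affine, then $\Hol(\cC)$ is solvable in polynomial time.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:core}, it suffices to evaluate a closed oriented network of proper cores. If they are binary matroids, insert $U_{1,2}$ in each edge and apply Proposition~\ref{prop:easy}.

Otherwise, consider the linear program that asks for a probability distribution on the feasible sets at each vertex such that, in each edge, the probabilities of the two elements sum to $1$. If it is infeasible, then the network has no solutions. If it is feasible, find for each vertex $v$ the family $\mathcal R_v$ of sets that have positive probability at some feasible point. By averaging, there is a feasible point $\mu$ whose support at each $v$ is $\mathcal R_v$.

Define $\mu'$ by taking, at each vertex, the symmetric difference of three independent samples from $\mu$. An element of probability $x$ now has probability $q(x)=3x(1-x)^2+x^3$. As $q(x)+q(1-x)=1$, the edge equations still hold. So the expected number of chosen elements is half the total.

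At each vertex, every infeasible set in the support of $\mu'$ contains more than half of the elements in the upper affine case, and fewer than half in the lower affine case. Every feasible set contains exactly half. Thus no infeasible set occurs, $\mu'$ is a feasible point, and each $\mathcal R_v$ is affine. Every solution of the network uses only sets from the families $\mathcal R_v$, so Gaussian elimination counts the solutions.
\end{proof}

\section{Hardness from excluded $3$-minors}

In this section we treat the collections that are not light. We begin with the two set systems in Theorem~\ref{thm:BCN}.

\begin{lemma}\label{lem:S3}
Suppose that $e_0$, $e_1$ and a twisted dual of $S_3$ are available. If some member of $\cC$ is not affine, then $\cC$ is hard.
\end{lemma}

\begin{proof}
Let the twisted dual be $(A_1\otimes A_2\otimes A_3)S_3$. All three non-zero vectors are available. Joining the third element to $A_3^{-T}j$ gives the matrix $A_1A_2^T$, and likewise $A_aA_b^T$ is available whenever $a\neq b$. The available invertible matrices are closed under products, so they form a group. With $A=A_1$, this group contains
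\[AA_2^{-1}=(A_1A_3^T)(A_2A_3^T)^{-1},\qquad AA_3^{-1}=(A_1A_2^T)(A_3A_2^T)^{-1},\]
and also $AA^T=(AA_2^{-1})(A_2A_1^T)$.

Thus $A^{\otimes3}S_3$ is available. By linking copies of it through $(AA^T)^{-1}$, and joining surplus elements to $A^{-T}j$, we build $A^{\otimes d}S_d$ from $O(d)$ vertices for every $d\geq1$. Use this network for a variable with $d$ occurrences. A vertex $f$ attached to such variables acts as the constraint $(A^T)^{\otimes E(f)}f$. So $\CSP(\cD)$ reduces to $\Hol(\cC)$ for each finite collection $\cD$ of such constraints with $f$ available.

Taking $f=A^{-T}e_0$ gives the constraint $e_0$. If $A\in\{I,\sigma\}$, then a member of $\cC$ that is not affine gives a constraint that is not affine. Otherwise one column of $A$ is $j$. Taking $f$ to be the identity matrix then gives $A^TA$, which has exactly three feasible sets and so is not affine. Now apply Theorem~\ref{thm:Faben}.
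\end{proof}

\begin{lemma}\label{lem:B1}
Suppose that $e_0$, $e_1$ and a twisted dual of $B_1$ are available. If some member of $\cC$ is not Fibonacci, then $\cC$ is hard.
\end{lemma}

\begin{proof}
We work entirely with transforms. We have all the non-zero real unary functions, namely $(1,1)$, $(\omega,\omega^2)$ and $(\omega^2,\omega)$, and by Lemma~\ref{lem:fib} we have a ternary block.

If its support is $\{001,110\}$, up to the order of the elements, then joining the first element to $(1,1)$ gives a block with support $\{01,10\}$. Attaching this to the third element of another copy gives support $\{000,111\}$. So we may assume that the ternary block has this support, with values $c$ and $c^2$. Joining one element to $(1,1)$ gives $\operatorname{diag}(c,c^2)$, and attaching two copies of this matrix to the ternary block gives $S_3$. Hence we have every $S_d$, and variables can be shared among any number of transforms.

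Call a function \emph{definable} if it is obtained from transforms of available set systems by multiplying functions, identifying variables, summing over variables, setting variables to $0$, and multiplying by non-zero constants. For example, $e_0(x)=S_2(x,0)$ and $(1,\omega)$ are definable.

We claim that $\CSP(\cD)$ reduces to $\Hol(\cC)$ for every finite collection $\cD$ of definable $\{0,1\}$-valued functions. Expand an instance using the definitions, and put one new variable $z$ in place of all the variables set to $0$. The answer is $\lambda Z(0)$, where $\lambda\neq0$ is known and $Z(z)$ is a sum of products of real functions. Complementing all the variables shows that $Z(1)=Z(0)^2$. Apply the real function $(\omega\lambda,\omega^2\lambda^2)$ to $z$ and sum over $z$. This gives a closed network with value
\[\omega\lambda Z(0)+(\omega\lambda Z(0))^2=\lambda Z(0),\]
since $\lambda Z(0)\in\F_2$. The claim follows. By Theorem~\ref{thm:Faben}, it remains to define a $\{0,1\}$-valued function that is not affine.

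Let $f\in\cC$ not be Fibonacci, and let $R$ be the support of $\tilde f$. The function $\tilde f^3$ is the indicator of $R$, so we may assume that $R$ is affine. Choose coordinates $x_1,\ldots,x_r$ that parametrize $R$. Each other coordinate is an affine function $y(x)$ over $\F_2$, and is not constant because $R$ is closed under complements. Summing over the other coordinates defines $\omega^{P(x)}$, for some multilinear polynomial $P$ over $\F_3$. If we first apply $(1,\omega)$ to $y$, then we define $\omega^{P(x)+y(x)}$ instead. Here the $\{0,1\}$-valued function $y$ is regarded as a multilinear polynomial over $\F_3$, and its degree is the number of variables on which it depends.

If $P$ and every $y$ had degree at most one, then $\tilde f$ would be a tensor product of blocks, contrary to Lemma~\ref{lem:fib}. So $\omega^Q$ is definable for some $Q$ of degree at least two. Choose a monomial of $Q$ of least degree subject to having degree at least two. Set the variables outside it to $0$, and identify all but one of the variables in it. Then cancel the terms of degree at most one, using $(1,\omega)$ and a constant. This defines the matrix $M=\left(\begin{smallmatrix}1&1\\1&\nu\end{smallmatrix}\right)$ with $\nu\in\{\omega,\omega^2\}$. The matrix product
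\[M^2=\begin{pmatrix}0&1+\nu\\1+\nu&1+\nu^2\end{pmatrix}\]
has exactly one zero entry. Cubing its entries gives a $\{0,1\}$-valued function that is not affine.
\end{proof}

Next we consider the case in which just two of the three minor operations are available.

\begin{lemma}\label{lem:two}
If $e_0$ is available and $e_1$ is not, then either $\cC$ is hard or all its members are affine.
\end{lemma}

\begin{proof}
If $S_3$ is available, then, as $j$ is available, we can build every $S_d$. So $\CSP(\cC\cup\{e_0\})$ reduces to $\Hol(\cC)$, and Theorem~\ref{thm:Faben} applies. Assume that $S_3$ is not available.

The empty set is feasible in every proper available set system. Otherwise, fixing to $0$ the elements outside a minimal feasible set would give $e_1^{\otimes m}$ with $m\geq1$, and $e_1$ would be available.

We show by induction on $|E(f)|$ that the feasible sets of each proper available $f$ are closed under symmetric difference. We may assume that $f$ has a minimal non-empty feasible set $X$. Fixing the elements outside $X$ to $0$ gives $S_{|X|}$. Joining an element of $S_d$ to $j$ gives $S_{d-1}$, so $|X|\leq2$.

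Use subscripts for the values to which the elements of $X$ are fixed. If $|X|=1$, then $f_0+f_1$ is available and $\emptyset$ is not feasible in it, so $f_0=f_1$. If $|X|=2$, then joining the two elements to each other gives $f_{00}+f_{11}$, and joining both to $j$ gives $f_{00}+f_{01}+f_{10}+f_{11}$. The empty set is feasible in neither, so $f_{00}=f_{11}$ and $f_{01}=f_{10}$. In both cases $f$ equals its twist on $X$. By induction, the feasible sets avoiding a given element of $X$ form a vector space. The feasible sets of $f$ form the span of this space and $X$.
\end{proof}

\begin{proposition}\label{prop:nonlight}
If $\cC$ is neither vanishing nor light, then either $\cC$ is hard or it satisfies the hypothesis of Proposition~\ref{prop:easy}.
\end{proposition}

\begin{proof}
Cutting an edge in a non-empty closed network of value $1$ gives an available matrix $B$ of trace $1$. If $B$ is invertible, then its characteristic polynomial is $t^2+t+1$. It permutes the three non-zero vectors cyclically, so $e_0$ and $e_1$ are available.

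Otherwise $B=u\otimes v$ with $\langle u,v\rangle=1$. Dualizing all members of $\cC$ affects neither the hypotheses nor the conclusion. So, up to the order of its elements, we may assume that $B$ is $e_0\otimes e_0$ or $e_0\otimes j$. In the first case $e_0$ is available. In the second, choose $f\in\cC$ and $Y\subseteq E=E(f)$ with $\hat f(Y)=1$ and $|Y|>|E|/2$. Take $|Y|$ copies of $B$, join their factors $j$ to the elements of $Y$, and join $|E-Y|$ of their factors $e_0$ to the other elements of $f$. By \eqref{eq:hat}, the value is $e_0^{\otimes(2|Y|-|E|)}$. So again $e_0$ is available.

By Lemma~\ref{lem:two}, we may now assume that $e_1$ is available too. Then all $3$-minors of members of $\cC$ are available. If some member is not a binary delta-matroid, then Theorem~\ref{thm:BCN} provides a twisted dual of $S_3$ or $B_1$. Lemmas~\ref{lem:S3} and~\ref{lem:B1} complete the proof.
\end{proof}

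\section{Light collections and the dichotomy}

For the next two lemmas, let $\cD$ be a finite collection of proper equicardinal set systems that contains $e_0$ and $e_1$. A set system is \emph{constructible} if it is the value of an oriented network over $\cD$. Constructible set systems are equicardinal, and remain constructible when elements are fixed. We abbreviate $\{1,3\}$ to $13$, and so on. The use of triples of feasible sets follows~\cite{MWX}, but here we must allow for cancellation modulo two.

\begin{lemma}\label{lem:square}
If some member of $\cD$ is not upper affine and some member is not lower affine, then there is a constructible set system $h$ on $\{1,2,3,4\}$ in which $13$, $14$ and $23$ are feasible and $24$ is not.
\end{lemma}

\begin{proof}
A \emph{bad square} of a set system is a list $(X_1,X_2,X_3,X_4)$ of sets of equal size, with empty symmetric difference, exactly three of whose terms are feasible. The terms are distinct, since if two were equal then so would be the other two.

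By hypothesis, some member $f$ has three feasible sets whose symmetric difference is infeasible and smaller than them by $m\geq0$. Some member $g$ has three whose symmetric difference is infeasible and larger by $n\geq0$. So $f$, $g$ or $f^{\otimes n}\otimes g^{\otimes m}$ has a bad square. Let $h$ be a constructible set system with a bad square, with ground set $E$ as small as possible.

Take any bad square of $h$, and let the \emph{type} of an element be the set of indices of the terms containing it. An element in none or all of the terms could be fixed, contrary to minimality. So every type has size two. Complementary types occur equally often: for instance, $|X_1|+|X_2|=|X_3|+|X_4|$ gives this for $12$ and $34$.

Let $p$ and $q$ be any elements of complementary types. We may assume that $X_4$ is infeasible, that $p$ has type $14$, and that $q$ has type $23$. Put $X_i'=X_i\triangle\{p,q\}$, and let $a,b,c,d$ be the values of $h$ at $X_1',X_2',X_3',X_4'$. We can fix $(p,q)$ to $(1,0)$, fix it to $(0,1)$, or join $p$ to $q$. At the four sets $X_i-\{p,q\}$, the resulting set systems take the values
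\[(1,b,c,0),\qquad(a,1,1,d),\qquad(1+a,1+b,1+c,d).\]
By minimality, none of these lists has exactly three ones. The first gives $(b,c)\neq(1,1)$, the second gives $a=d$, and the third then gives $(b,c)\neq(0,0)$.

Hence $(X_2,X_2',X_3,X_3')$ is a bad square of $h$. No element is in none or all of its terms, so $X_2\triangle X_3=E-\{p,q\}$. This says that, in the original square, $p$ and $q$ are the only elements of their types. We have shown that each type occurs at most once in any bad square of $h$.

In the new square, every element other than $p$ and $q$ has type $12$ or $34$. There is such an element, as $X_2\neq X_3$. So there are exactly two, say $r$ and $s$, and the terms of the square are $qr$, $pr$, $qs$ and $ps$. Renaming the elements gives the result.
\end{proof}

The operation used in the next proof is the handle slide of Moffatt and Mphako-Banda~\cite{MMB}.

\begin{lemma}\label{lem:oriented}
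Suppose, in addition, that some member of $\cD$ is not a binary matroid. Then evaluating closed oriented networks over $\cD$ is $\PP$-complete.
\end{lemma}

\begin{proof}
Let $h$ be as in Lemma~\ref{lem:square}. Let $N_m$ be the set system with exactly two feasible sets, which are complementary and have size $m$. We first construct $N_2$.

Suppose that neither $12$ nor $34$ is feasible in $h$. Take a second copy of $h$, with primed elements, and join $2$ to $4'$ and $3$ to $1'$. The value has feasible sets $14$ and $2'3'$, so it is $N_2$.

Suppose instead that $12$ or $34$ is feasible. If $12$ is, then fixing element $1$ to $1$ gives $U_{1,3}$, and fixing element $4$ to $0$ gives $U_{2,3}$. If $34$ is, use the elements $3$ and $2$ in the same way. Joining $U_{1,3}$ to $U_{2,3}$ by one edge gives a set system on $\{a,b,c,d\}$ whose feasible sets are all the pairs except $ab$. Given a constructible $f$ with elements $p$ and $q$, join $p$ to $a$ and $q$ to $c$, and rename $b$ and $d$ as $p$ and $q$. The value $f'$ satisfies
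\[f'(X)=\begin{cases}f(X)+f(X\triangle\{p,q\})&\text{if $q\in X$ and $p\notin X$,}\\ f(X)&\text{otherwise.}\end{cases}\]
This operation is an involution. It takes binary matroids to binary matroids, since on a representation it adds column $p$ to column $q$.

Start with a member of $\cD$ that is not a binary matroid, and a feasible set $B$. For $p\in B$ and $q\notin B$, the operation changes the feasibility of $B\triangle\{p,q\}$, and of no other set $X$ with $|X\triangle B|\leq2$. So we can construct a set system in which $B$ is the only feasible set with $|X\triangle B|\leq 2$. It is not a binary matroid, so it has another feasible set. Choose one, $B'$, with $|B\triangle B'|$ least. Fixing the elements outside $B\triangle B'$ gives $N_m$ with $m\geq2$. Joining two elements on opposite sides of $N_m$ gives $N_{m-1}$, so we obtain $N_2$.

Joining $N_m$ to $N_2$ by one edge gives $N_{m+1}$, so every $N_m$ can be built from $O(m)$ vertices. Now take a graph without isolated vertices. For each vertex $u$, take a copy of $N_{\deg u}$, with feasible sets $P_u$ and $Q_u$. For each edge $uv$, take a copy of $h$ and join its elements $1,2,3,4$ to unused elements of $Q_u,P_u,Q_v,P_v$ respectively. Since $24$ is infeasible and $13$, $14$ and $23$ are feasible, the solutions correspond to the vertex covers $\{u:P_u\text{ is chosen}\}$. Apply Theorem~\ref{thm:Faben}.
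\end{proof}

We can now prove the dichotomy.

\begin{theorem}\label{thm:main}
Let $\cC$ be a finite collection of proper set systems with non-empty ground sets. Then $\Hol(\cC)$ is solvable in polynomial time if
\begin{enumerate}
\item every member of $\cC$ is affine, or
\item every member of $\cC$ is a binary delta-matroid, or
\item every member of $\cC$ is Fibonacci, or
\item $\cC$ is light, and its proper cores are all binary matroids, all upper affine, or all lower affine, or
\item $\cC$ is vanishing.
\end{enumerate}
In all other cases $\Hol(\cC)$ is $\PP$-complete.
\end{theorem}

\begin{proof}
Case (5) is trivial, and Propositions~\ref{prop:easy} and~\ref{prop:lighteasy} cover (1)--(4). Suppose that none of the conditions holds. By Proposition~\ref{prop:nonlight}, we may assume that $\cC$ is light. Let $\cD$ consist of the proper cores together with $e_0$ and $e_1$. Since (4) fails, Lemma~\ref{lem:oriented} applies to $\cD$.

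Cut an edge in a non-empty closed network over $\cC$ of value $1$. By Lemma~\ref{lem:core}, the resulting available set system is light and its core has exactly one feasible set. So this core is $e_0\otimes e_1$, up to the order of its elements.

A solution of a closed oriented network over $\cD$ chooses half of all the elements, and half of the elements of each core. So there are no solutions unless the added vertices $e_0$ and $e_1$ are equal in number. In that case we can group them into copies of $e_0\otimes e_1$. Every vertex is now the core of a member of a fixed finite collection of available light set systems. By Lemma~\ref{lem:core}, the oriented problem reduces to $\Hol(\cC)$.
\end{proof}

Condition (4) cannot be omitted. Let $D_3$ be the set system of all proper subsets of a three-element set, and let $f=D_3\otimes j^{\otimes3}$. The feasible sets of $\hat f$ are $\emptyset$ and $E(D_3)$, so $\{f\}$ satisfies (4). Joining each element of $D_3$ to a factor $j$ gives the value $1$, so (5) fails. Conditions (1)--(3) fail because $D_3$ has seven feasible sets and is a twisted dual of $S_3$.

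\section{Vanishing collections}

It remains to make condition (5) explicit. Let $k$ be the algebraic closure of $\F_2$, let $V=k^2$, let $G=\mathrm{SL}_2(k)$, and let $T$ be its diagonal subgroup. The group $G$ preserves $\varepsilon$, which we use to identify $V$ with its dual. We need the following standard facts, in which $v$ is a vector in a finite-dimensional rational $G$-module.

\begin{enumerate}
\item[(G1)] The invariants in $V^{\otimes n}$ are spanned by the tensor products of copies of $U_{1,2}$, with the factors in any order~\cite{DP}.
\item[(G2)] If $Gv$ is not closed, then $\lim_{s\to0}\lambda(s)v$ exists for some non-trivial one-parameter subgroup $\lambda$ \cite[Theorem~1.4]{Kempf}. If $T$ fixes $v$, then $Gv$ is closed \cite[Section~2.13]{Steinberg}.
\item[(G3)] If $H$ is the scheme-theoretic stabilizer of $v$, then the orbit map identifies $G/H$ with $Gv$ \cite[Chapter~7]{Milne}. So, if $Gv$ is closed, every right $H$-invariant regular function on $G$ is a polynomial in the coordinates of $gv$.
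\item[(G4)] Let $N=2^r-1$ and $\St=\operatorname{Sym}^NV$. For each finite-dimensional rational $G$-module $Y$, we have $H^1(G,Y\otimes\End\St)=0$ when $r$ is large enough.
\end{enumerate}

To see (G4), note that every $\binom Ni$ is odd, so the symmetric tensors in $V^{\otimes N}$ map isomorphically onto $\St$. Thus $\St$ is a Weyl module. It is also the image of an equivariant idempotent $\theta$ of $V^{\otimes N}$ that fixes $e_0^{\otimes N}$. When $N$ exceeds the absolute values of the weights of $Y$, the tensor identity and Kempf's vanishing theorem give $\St\otimes Y$ a good filtration. Hence $\operatorname{Ext}^1_G(\St,\St\otimes Y)=0$; see \cite[I.4.8, II.4.5 and II.4.13]{Jantzen}. Our use of this module is modelled on Haboush's proof of geometric reductivity~\cite{Haboush}.

\begin{lemma}\label{lem:stab}
Let $\cD$ be a finite collection of set systems with non-empty ground sets, and let $v=(f)_{f\in\cD}\in\bigoplus_{f\in\cD}V^{\otimes E(f)}$.
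\begin{enumerate}
\item[(i)] Suppose that $v$ is fixed by $I+cD$, where $D$ is a non-zero nilpotent matrix over $k$, and $c$ is either a non-zero element of $k$ or the class of $\tau$ in $k[\tau]/(\tau^2)$. Then every non-empty closed oriented network over $\cD$ has value $0$.
\item[(ii)] If $Gv$ is closed and the scheme-theoretic stabilizer of $v$ is contained in $T$, then some non-empty closed oriented network over $\cD$ has value $1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), cut an edge. This gives an endomorphism of $V$ whose trace is the value of the network. It commutes with $I+cD$, and so with $D$. It is therefore a linear combination of $I$ and $D$, and has trace $0$.

For (ii), let $\mathcal A$ be the $k$-span of the endomorphisms of tensor powers of $V$ that are values of oriented networks over $\cD\cup\{U_{1,2}\}$. The vertex $U_{1,2}$ acts as a plain wire. So $\mathcal A$ contains all permutations of tensor factors, and is closed under composition and tensor products. Let $\pi=\operatorname{diag}(1,0)$. We first show that $\pi\otimes\theta\in\mathcal A$ when $r$ is large.

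The entries of $\Phi(g)=g\pi g^{-1}$ are right $T$-invariant. By (G3), there are tensor products $f_1,\ldots,f_m$ of members of $\cD$, possibly including the empty product, such that these entries lie in the image $Q$ of
\[\rho\colon M=\bigoplus_iV^{\otimes E(f_i)}\to k[G],\qquad\rho(w)(g)=\sum_i\varepsilon(gf_i,w_i).\]
This map is equivariant for left translation, and $\Phi$ is an invariant element of $Q\otimes\End V$. Apply (G4) with $Y=\ker\rho\otimes\End V$. It shows that $\Phi\otimes\mathrm{id}_{\St}$ lifts to an invariant element of $M\otimes\End V\otimes\End\St$.

Regard $\End\St$ as a summand of $\End V^{\otimes N}$, with $\mathrm{id}_{\St}=\theta$. The lift then consists of invariants $\Psi_i\in V^{\otimes E(f_i)}\otimes\End V^{\otimes(N+1)}$. Evaluating at $g=I$ shows that $\pi\otimes\theta$ is the sum of the contractions of $\Psi_i$ with $f_i$. By (G1), it lies in $\mathcal A$.

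Now work on $V^{\otimes N}\otimes V^{\otimes N}$. Apply $\pi\otimes\theta$ a total of $N$ times, with $\theta$ always on the last $N$ factors and $\pi$ on each of the first $N$ in turn. This gives $\pi^{\otimes N}\otimes\theta\in\mathcal A$. Likewise $\theta\otimes\pi^{\otimes N}\in\mathcal A$. The product of these two maps has trace $\operatorname{tr}(\theta\pi^{\otimes N})^2=1$, since $\theta$ fixes $e_0^{\otimes N}$.

This trace is a linear combination of values of non-empty closed oriented networks over $\cD\cup\{U_{1,2}\}$, so one of them has value $1$. A component made only of copies of $U_{1,2}$ has two solutions, so there is no such component. Suppressing the wires gives the required network.
\end{proof}

For a set system $f$ and a subset $Y$ of $E(f)$, define
\[p_{f,Y}(t)=\sum_{Z\supsetneq Y}\hat f(Z)\,t^{|Z-Y|-1}\in\F_2[t].\]

\begin{theorem}\label{thm:vanishing}
The collection $\cC$ is vanishing if and only if at least one of the following holds.
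\begin{enumerate}
\item The polynomials $p_{f,Y}$, for $f\in\cC$ and $Y\subseteq E(f)$, have a common zero in $k$.
\item $\cC$ is light, and each core is equal to its dual.
\item $\cC$ is light and, in each core, every set of size $|E|/2-1$ lies in an even number of feasible sets.
\item $\cC$ is light and, in each core, every set of size $|E|/2+1$ contains an even number of feasible sets.
\end{enumerate}
\end{theorem}

\begin{proof}
We have $\langle x,y\rangle=\varepsilon(x,y)+\langle j,x\rangle\langle j,y\rangle$ and $\langle j,x\rangle=\varepsilon(j,x)$. Expanding each edge writes the value of a non-empty closed network over $\cC\cup\{j\}$ as a sum of values of non-empty closed oriented networks over $\cC\cup\{j\}$, and conversely. With Lemma~\ref{lem:avail}, this shows that $\cC$ is vanishing if and only if all these oriented networks have value $0$.

Let $J$ be the all-ones matrix, which is nilpotent. The scheme-theoretic stabilizer of $j$ in $G$ consists of the matrices $u(t)=I+tJ$. As $u(t)e_1=e_1+tj$, equation \eqref{eq:hat} gives
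\begin{equation}\label{eq:u}
u(t)f-f=t\sum_Yp_{f,Y}(t)\,e_1^Yj^{E-Y}.
\end{equation}

Suppose that (1) holds. If the common zero is $c\neq0$, then $u(c)$ fixes every member of $\cC\cup\{j\}$. If it is $0$, then $u(\tau)$ does, where $\tau^2=0$. By Lemma~\ref{lem:stab}(i), $\cC$ is vanishing. Conditions (2), (3) and (4) say, respectively, that the cores are fixed by $\sigma=I+J$, by $\left(\begin{smallmatrix}1&\tau\\0&1\end{smallmatrix}\right)$ and by $\left(\begin{smallmatrix}1&0\\\tau&1\end{smallmatrix}\right)$. In these cases $\cC$ is vanishing by Lemmas~\ref{lem:core} and~\ref{lem:stab}(i).

Now suppose that all four conditions fail. Assume first that $\cC$ is not light, and let $v$ be the vector defined by $\cD=\cC\cup\{j\}$. The polynomials $p_{f,Y}$ generate the unit ideal, so by \eqref{eq:u} the stabilizer of $v$ is trivial as a scheme.

If $Gv$ is not closed, take $\lambda$ as in (G2), with weights $m>0$ and $-m$ on $V$. Since $\lambda(s)j$ has a limit, $j$ has weight $m$. Some vector $w=e_1+cj$ then has weight $-m$. Choose a member $f$ that is not light, and a largest feasible set $Z$ of $\hat f$. In the basis $\{j,w\}$, the coefficient of $w^Zj^{E-Z}$ in $f$ is $1$. This tensor has weight $m(|E|-2|Z|)<0$, so $\lambda(s)f$ has no limit, a contradiction. Thus Lemma~\ref{lem:stab}(ii) applies, and $\cC$ is not vanishing.

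Finally, assume that $\cC$ is light, and let $v$ be the vector defined by the collection of cores. It is fixed by $T$, so its orbit is closed. Let $H\supseteq T$ be its stabilizer. The Lie algebra of $H$ is $T$-stable, so it is spanned by weight vectors. It contains neither root vector, since (3) and (4) fail. Hence it is the Lie algebra of $T$, and $H$ is smooth with identity component $T$. So $H$ lies in the normalizer $T\cup\sigma T$, and $H=T$ because (2) fails. By Lemmas~\ref{lem:stab}(ii) and~\ref{lem:core}, $\cC$ is not vanishing.
\end{proof}

Condition (1) is tested by computing a greatest common divisor. Conditions (2)--(4), and the first four conditions of Theorem~\ref{thm:main}, are finite checks. Combining the two theorems gives our last result.

\begin{corollary}
There is an algorithm that, given a finite collection $\cC$ of set systems, decides which side of the dichotomy in Theorem~\ref{thm:main} contains $\Hol(\cC)$.
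\end{corollary}

\end{document}
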